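\documentclass[a4paper, reqno, 11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title[Oscillations in Elastodynamics]{Cancellation and Persistence of Oscillations in One-Dimensional Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

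\begin{abstract}
We study whether oscillations survive the vanishing viscosity limit in one-dimensional viscoelasticity with an increasing stress. The classical compensated compactness theorems require that the stress change convexity at most once. We remove this restriction for nonlinear stresses that are analytic up to infinity, polynomials in particular, and for generic smooth stresses. In these cases the viscous approximations converge strongly, and the equations of elasticity have global weak solutions for all data of finite energy. The restriction cannot be removed for every smooth stress. We construct one with exactly two inflection points for which the equations of elasticity have a nonconstant real analytic solution, periodic in space and time. It generates oscillations that are sustained in the vanishing viscosity limit.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

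A hyperbolic-parabolic system has two ways of removing oscillations present in its data. Diffusion may damp them, or the nonlinearity of the hyperbolic part may steepen them into shocks. Both mechanisms are at work in the equations of a viscoelastic bar,
\begin{equation}\label{visc}
u_t = v_x\, , \qquad v_t = \sigma(u)_x + \eps\, v_{xx}\, .
\end{equation}
Tzavaras \cite{Tz1}, building on an example in \cite{KLST}, showed that oscillations can be sustained in systems of this type when the stress $\sigma$ is not monotone. Their effective equations are derived in \cite{Tz2,Tz3}. When $\sigma'>0$ the viscosity does damp the shortest waves. However, the linear calculation in \cite[sec 2.2]{Tz1} shows that it has little effect on wavelengths much larger than $\sqrt\eps$. As $\eps\to0$, such waves can only be cancelled by the nonlinearity of the equations of elasticity
\begin{equation}\label{elast}
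u_t = v_x\, , \qquad v_t = \sigma(u)_x\, .
\end{equation}
They are not cancelled if $\sigma$ is affine on an interval. The question whether this is the only obstruction goes back to Tartar \cite{Ta}.

A second reason to ask the question is the existence theory for \eqref{elast} with large data, which rests on the strong convergence of approximations such as \eqref{visc}. Tartar observed that the Young measure $\nu$ of an approximating sequence satisfies
\begin{equation}\label{tartar}
\av{\eta_1 q_2 - \eta_2 q_1} = \av{\eta_1}\av{q_2} - \av{\eta_2}\av{q_1}\, , \qquad \av{f} = \int f\, d\nu\, ,
\tag{T}
\end{equation}
for entropy pairs $(\eta_j,q_j)$. DiPerna \cite{Di} proved that a compactly supported solution of \eqref{tartar} is a Dirac mass if $\sigma''$ vanishes at no more than one point. The method was developed further by Serre \cite{Se}, Gripenberg \cite{Gr}, Perthame and Tzavaras \cite{PT}, and Chen, Li and Li \cite{CLL}. It was extended to unbounded approximations by Lin \cite{Li}, Shearer \cite{Sh}, and Serre and Shearer \cite{SS}; see also \cite{Da}. To our knowledge, all these results on \eqref{elast} require that $\sigma''$ change sign at most once. The classical argument shows that certain averages of $\sigma''$ vanish, and this yields no contradiction when there are several inflection points. The convergence of \eqref{visc} has thus remained open for a stress as simple as $\sigma(u)=u-u^3+u^5$. In the opposite direction, Greenberg and Rascle \cite{GR} found time-periodic solutions for a special stress with discontinuous second derivative; see also \cite{GP}.

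We show that the answer to Tartar's question is positive for large classes of stresses, with any number of inflection points, and negative in general. In section \ref{sec:ent} the entropy equation is written as a Dirac system whose potential measures the nonlinearity of $\sigma$. A nontrivial solution of \eqref{tartar} turns out to require a wave that, for a while, crosses this potential without being reflected. This is the point of view of the whole article.

Section \ref{sec:fin} contains the main result. Suppose that $\sigma'>0$ and that $\sigma$ is a nonlinear polynomial, or more generally is nonaffine and analytic up to $u=\pm\infty$ in the sense of \eqref{H1}, \eqref{H2} below. Then every solution of \eqref{tartar} of finite energy is a Dirac mass (Theorem \ref{thm:red}). The same holds for a generic smooth stress of prescribed growth (Theorem \ref{thm:gen}). For all these stresses the solutions of \eqref{visc} converge strongly along subsequences, even when the data oscillate, and \eqref{elast} has a global weak solution for all periodic data of finite energy (Theorem \ref{thm:visc}). In section \ref{sec:bdd} we treat bounded oscillations. They cancel for every nonaffine real analytic stress such that $\int\sqrt{\sigma'}\,du$ diverges at both ends of the line (Theorem \ref{thm:bdd}).

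Finally, in section \ref{sec:sust} we consider the stress defined parametrically by
\[
u = \int_0^r h^{-2}\, , \qquad \sigma = \int_0^r h^{2}\, , \qquad h(r) = \frac{K+r-\sin r}{K+r+\sin r}\, ,
\]
with $K$ large. For this stress \eqref{elast} has an explicit real analytic solution that is periodic in $x$ and $t$ and never forms shocks. Only two inflection points lie in its range, so the hypothesis in DiPerna's theorem is optimal (Theorem \ref{thm:ex}). The example should be compared with the breakdown theorems of Lax \cite{La64} and of Klainerman and Majda \cite{KM}. It also differs from the periodic solutions of Temple and Young \cite{TY} for gas dynamics, which rely on a nonconstant entropy profile.

Several tools are borrowed. Entropies supported in half-planes were used in \cite{Se,Sh}, and the trace measures of section \ref{sec:bdd} are those of \cite{Di}. The functions of Lemma \ref{lem:weyl} are Weyl functions of a Dirac operator, and our use of Liouville's theorem parallels the Borg-type theorems of spectral theory \cite{CG}. The potential in section \ref{sec:sust} is of von Neumann--Wigner type \cite{NW} and comes from a binary Darboux transformation \cite{MS}.

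\section{Entropies as waves in a potential}\label{sec:ent}

Throughout, $\sigma$ is smooth, $\sigma'>0$ and, without loss of generality, $\sigma(0)=0$. The stored energy is $W(u)=\int_0^u\sigma$.

\subsection{The Dirac system}
Set
\[
c=\sqrt{\sigma'}\, , \qquad h=\sqrt c\, , \qquad r=\int_0^u c\, , \qquad
\beta=\frac1h\frac{dh}{dr}=\frac{\sigma''}{4(\sigma')^{3/2}}\, .
\]
We regard $c$, $h$, $\beta$ as functions of $u$ or of $r$, as convenient. Except in section \ref{sec:sust}, we assume that
\begin{equation}\label{H0}
u\mapsto r \quad\mbox{maps $\R$ onto $\R$}.
\tag{H$_0$}
\end{equation}
The Riemann invariants are $w=\frac12(v+r)$ and $z=\frac12(v-r)$. Thus $r=w-z$, $\del_w=\del_v+\del_r$ and $\del_z=\del_v-\del_r$. For smooth solutions, \eqref{elast} is equivalent to
\begin{equation}\label{diag}
w_t=c\,w_x\, , \qquad z_t=-c\,z_x\, .
\end{equation}

An entropy pair $(\eta,q)$ is a solution of $q_v=\eta_u$, $q_u=\sigma'\eta_v$, so that $\eta_t=q_x$ along smooth solutions of \eqref{elast}. We allow complex values. The substitution
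\[
\eta=\frac{A+B}{h}\, , \qquad q=h(A-B)
\]
turns these equations into the Dirac system
\begin{equation}\label{dirac}
A_z=-\beta(w-z)\,B\, , \qquad B_w=\beta(w-z)\,A\, .
\end{equation}
We refer to $\psi=(A,B)$ also as an entropy, and note that
\begin{equation}\label{cross}
\eta_1q_2-\eta_2q_1=2(B_1A_2-A_1B_2)\, .
\end{equation}
The system \eqref{dirac} is invariant under translations in $v$. It is also invariant under the reflection $v\mapsto-v$, which acts by
\begin{equation}\label{refl}
(A,B)(w,z)\mapsto(B,A)(-z,-w)\, , \qquad (\eta,q)(u,v)\mapsto(\eta,-q)(u,-v)\, .
\end{equation}

\subsection{Plane waves and the commutation relation}
A \emph{plane wave} of frequency $k$ is an entropy $\psi=e^{ikw}\big(a(r),b(r)\big)$. Its amplitudes solve
\begin{equation}\label{ode}
a'=\beta b\, , \qquad b'=-ik\,b+\beta a\, ,
\end{equation}
and are determined by their value $\mathbf e\in\C^2$ at a base point $r_0$. For $k=0$ the plane waves are exactly the constant pairs $(\eta,q)$. Solutions of \eqref{ode} satisfy
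\begin{equation}\label{flux}
\big(|a|^2-|b|^2\big)'=-2\im k\,|b|^2\, ,
\end{equation}
and $\theta=b/a$ solves the Riccati equation
\begin{equation}\label{ricc}
\theta'=-ik\,\theta+\beta\,(1-\theta^2)\, .
\end{equation}
For real $k$, the quantity $|a|+|b|$ grows away from $r_0$ at most by the factor $\exp\big|\int_{r_0}^r|\beta|\big|$.

When dealing with unbounded sequences we impose the growth hypothesis
\begin{equation}\label{H1}
\sigma'(u)=(1+u^2)^{m/2}e^{g(u)}\, , \qquad m\ge0\, , \quad g\in C^\infty(\R)\, , \quad g'\in L^1(\R)\, .
\tag{H$_1$}
\end{equation}
It implies \eqref{H0}, and $W$ is comparable to $|u|^{m+2}$ for large $|u|$. Since $\beta\,dr=\frac14\,d\log\sigma'$, it also gives $\big|\int_0^r|\beta|\big|\le\log h+C$. Hence plane waves of real frequency satisfy
\begin{equation}\label{bound}
|\eta|\le C|\mathbf e|\, , \qquad |q|\le C|\mathbf e|\,c(u)\, ,
\end{equation}
where $C$ depends only on $r_0$, $m$, $\sup|g|$ and $\|g'\|_{L^1}$.

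Let $\nu$ be a probability measure on the $(u,v)$-plane. Assume either that it has compact support, or that \eqref{H1} holds and $\av{v^2+W(u)}<\infty$. We call $\nu$ a \emph{Tartar measure} if \eqref{tartar} holds for all plane waves of real frequency. With the notation $\cM\psi=(\av\eta,\av q)^T$, the right side of \eqref{tartar} is $\det(\cM\psi_1,\cM\psi_2)$.

By Fubini's theorem, \eqref{tartar} extends to superpositions of plane waves whose data $\mathbf e(k)$ are integrable in $k$. If $\nu$ has compact support, then \eqref{tartar} holds for all smooth entropies. Indeed, \eqref{dirac} has finite speed of propagation in the variable $r$. Any smooth entropy therefore agrees on $\supp\nu$ with one having compactly supported data on $r=0$, and the latter is such a superposition. The class of Tartar measures is invariant under $v\mapsto-v$.

\subsection{Waves incident from infinity}
The analyticity hypothesis, which supplements \eqref{H1}, is
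\begin{equation}\label{H2}
\begin{gathered}
\mbox{$\sigma$ is not affine, $g$ is real analytic on $\R$, and near each}\\
\mbox{of $u=\pm\infty$ it is given by a convergent power series in $1/u$.}
\end{gathered}
\tag{H$_2$}
\end{equation}
Every nonlinear polynomial with $\sigma'>0$ satisfies \eqref{H1} and \eqref{H2}.

Under these hypotheses there is $\delta>0$ such that $\beta$ extends to a bounded holomorphic function on
\[
\Sigma=\{r\in\C:\ |\im r|<2\delta(1+|\re r|)\}\, ,
\]
with $\beta\to0$ as $|r|\to\infty$. To see this, note that $r(u)$ extends holomorphically to the far part of a sector around the positive axis, where $r=Cu^{1+m/2}(1+o(1))$. By Rouch\'e's theorem it has a holomorphic inverse on the far part of a narrower sector, and there $\beta=O(1/|r|)$. The same holds at $-\infty$, and $\beta$ is real analytic on the compact interval in between.

\begin{lemma}\label{lem:weyl}
Assume \eqref{H1}, \eqref{H2}. There are solutions $\theta^-(r,k)$ and $\theta^+(r,k)$ of \eqref{ricc} on $r\in\R$, defined for $k\neq0$ with $\im k\le0$ and $\im k\ge0$ respectively, with the following properties.
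\begin{itemize}
\item[(i)] $|\theta^\mp|<1$, and $\theta^\mp(r,\cdot)$ is holomorphic in a neighborhood of its domain.
\item[(ii)] For real $k\ne0$, the difference $d(k)=\theta^-(0,k)-\theta^+(0,k)$ satisfies $|d(k)|\le Ce^{-\delta|k|}$.
\item[(iii)] $d(k)\neq0$ for almost every real $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi_0=\arctan\delta$ and, for $\rho\ge0$,
\[
D_\rho=\{r:\ \re r<1-\rho\, ,\ -\delta<\im r<\delta(2-\re r)\}\subset\Sigma\, .
\]
This set is invariant under $r\mapsto r-\tau e^{-i\varphi}$ for $\tau\ge0$ and $0\le\varphi\le\varphi_0$. Fix $k$ and $\varphi$ with $\kappa:=-\im(ke^{-i\varphi})>0$, and choose $\rho$ so large that $|\beta|\le\kappa/4$ on $D_\rho$. The map
\[
\theta\mapsto e^{-i\varphi}\int_0^\infty\exp\big(-ik\tau e^{-i\varphi}\big)\,\big[\beta(1-\theta^2)\big](r-\tau e^{-i\varphi})\,d\tau
\]
is a contraction, with constant $\frac12$, on the set of holomorphic functions on $D_\rho$ bounded by one. Its fixed point $\theta^-$ solves \eqref{ricc}, is bounded by $\frac12$, and depends holomorphically on $k$.

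Two solutions of \eqref{ricc} satisfy
\begin{equation}\label{diff}
(\theta_1-\theta_2)'=-\big(ik+\beta(\theta_1+\theta_2)\big)(\theta_1-\theta_2)\, .
\end{equation}
If both are bounded on a ray $r-\tau e^{-i\varphi}$, then their difference either vanishes or grows like $e^{\kappa\tau+o(\tau)}$. It therefore vanishes, and $\theta^-$ does not depend on the choice of $\varphi$ and $\rho$.

The choices $\varphi=0$ and $\varphi=\varphi_0$ cover the half-plane $\im k<0$ and a neighborhood of the half-line $k>0$. We continue $\theta^-=b/a$ to all real $r$ by means of the linear system \eqref{ode}. For $\im k\le0$, the identity \eqref{flux} shows that $|a|^2-|b|^2$ stays positive, so $|\theta^-|<1$. By uniqueness, $\theta^-(r,-\bar k)=\overline{\theta^-(r,k)}$ for real $r$ and $\im k<0$. This formula provides the continuation across $k<0$.

Let $\tilde\theta^-$ be the function constructed in the same way from the potential $-\beta(-r)$, and set $\theta^+(r,k)=\overline{\tilde\theta^-(-\bar r,\bar k)}$. It solves \eqref{ricc}, and (i) is proved.

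For large $k>0$ we may take $\varphi=\varphi_0$ and $\rho=0$. Then $\theta^-$ and $\theta^+$ are both holomorphic and bounded by one near the segment $[0,i\delta]$. Integrating \eqref{diff} along this segment gives $2\ge|d(k)|\,e^{\delta k-C}$. Since $|d|\le2$ and $d(-k)=\overline{d(k)}$, this proves (ii).

Suppose that (iii) fails. By analyticity and symmetry, $d(k)=0$ for all real $k\ne0$. Then $\theta^-(r,k)=\theta^+(r,k)$ for all such $k$ and all real $r$. For fixed $r$ the two functions fit together to form a bounded holomorphic function on $\C\setminus\{0\}$, which is independent of $k$ by Liouville's theorem. Now \eqref{ricc} forces first $\theta\equiv0$ and then $\beta\equiv0$, contrary to \eqref{H2}.
\end{proof}

\section{Cancellation of oscillations of finite energy}\label{sec:fin}

\subsection{Reduction of the Young measure}
For $f\in C_c^\infty(\R)$ write $f(w)=\int\hat f(k)e^{ikw}dk$. We say that a bounded measurable function $F(k)$ \emph{has a gap} on an open interval $I$ if
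\[
\int\hat f\,F\,dk=0\qquad\mbox{for all } f\in C_c^\infty(I)\, .
\]
This means that the Fourier transform of $F$ vanishes on $I$. If $F$ has a gap on $I$, then $e^{-ik\xi}F$ has a gap on $I-\xi$.

Let $\cH^-$ and $\cH^+$ be the algebras of bounded holomorphic functions on $\{\im k<0\}$ and $\{\im k>0\}$, identified with their boundary values. If $G\in\cH^-$, a shift of the contour shows that
\begin{equation}\label{pw}
\int\hat f(k)\,G(k)\,e^{ikw}\,dk=0\qquad\mbox{for } w\le\inf\supp f\, .
\end{equation}
When $f\in C_c^\infty(\xi,\infty)$, the function of $w$ defined by this integral is thus an $H^1$ limit of functions in $C_c^\infty(\xi,\infty)$. Convergence in $H^1$ implies $L^1$ convergence of the Fourier transforms. It follows that
\begin{equation}\label{mult}
\mbox{multiplication by } G\in\cH^- \mbox{ preserves a gap on } (\xi,\infty)\, .
\end{equation}
The corresponding statements hold for $\cH^+$ and $(-\infty,\xi)$.

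Lemma \ref{lem:weyl} provides the plane waves
\[
\psi_k^\mp=e^{ikw}\,\gamma^\mp(r,k)\,\big(1,\theta^\mp(r,k)\big)\, , \qquad \gamma^\mp(r,k)=\exp\int_0^r\beta\,\theta^\mp\, .
\]
For each $r$, the functions $\theta^\mp$, $\gamma^\mp$ and $1/\gamma^\mp$ belong to $\cH^\mp$. By \eqref{pw}, the entropy $\int\hat f\,\psi_k^-\,dk$ vanishes on $\{w\le\xi\}$ when $f\in C_c^\infty(\xi,\infty)$. Likewise, $\int\hat f\,\psi_k^+\,dk$ vanishes on $\{w\ge\xi\}$ when $f\in C_c^\infty(-\infty,\xi)$.

\begin{theorem}\label{thm:red}
If $\sigma$ satisfies \eqref{H1} and \eqref{H2}, then every Tartar measure is a Dirac mass.
\end{theorem}

\begin{proof}
\emph{Step 1. There is $\bar w\in\R$ such that $k\mapsto\cM\psi_k^-$ has a gap on $(\bar w,\infty)$ and $k\mapsto\cM\psi_k^+$ has a gap on $(-\infty,\bar w)$.}

Let $M(k)$ be the $2\times2$ matrix for which $M(k)\mathbf e=\cM\psi$, where $\psi$ is the plane wave with data $\mathbf e$ at $r=0$. By \eqref{bound} and dominated convergence, $M$ is bounded and continuous on $\R$. The matrix $M(0)$ is invertible, because the plane waves of frequency zero are the constant pairs. We have $\cM\psi_k^\mp=M(k)\big(1,\theta^\mp(0,k)\big)^T$, and these vectors are nonzero for small $k\neq 0$.

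Consider the subspaces of $\C^2$
\[
V^-(\xi)=\Big\{\int\hat f\,\cM\psi_k^-\,dk:\ f\in C_c^\infty(\xi,\infty)\Big\},\quad
V^+(\xi)=\Big\{\int\hat f\,\cM\psi_k^+\,dk:\ f\in C_c^\infty(-\infty,\xi)\Big\}.
\]
The first decreases with $\xi$ and the second increases. The entropies that define $V^-(\xi)$ and $V^+(\xi)$ live on opposite sides of the line $w=\xi$. Hence \eqref{tartar} gives $\det(X,Y)=0$ for $X\in V^-(\xi)$ and $Y\in V^+(\xi)$. Set
\[
\xi^-=\sup\{\xi:\ V^-(\xi)\ne0\}>-\infty\, , \qquad \xi^+=\inf\{\xi:\ V^+(\xi)\ne0\}<\infty\, .
\]
It suffices to prove that $\xi^-\le\xi^+$, for we may then take $\bar w=\xi^-$.

Otherwise, choose $\xi^+<\xi_1<\xi_2<\xi^-$. For $j=1,2$ the spaces $V^-(\xi_j)$ and $V^+(\xi_j)$ are nonzero, so they are one and the same line. By monotonicity this line does not depend on $j$. Let $\ell$ be a nonzero row vector that annihilates it, and write $\ell M(k)=\big(L_1(k),L_2(k)\big)$. Then
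\begin{equation}\label{twogaps}
\begin{aligned}
&L_1+\theta^-(0,\cdot)\,L_2\quad\mbox{has a gap on }(\xi_1,\infty)\, ,\\
&L_1+\theta^+(0,\cdot)\,L_2\quad\mbox{has a gap on }(-\infty,\xi_2)\, .
\end{aligned}
\end{equation}
The difference $d(k)L_2(k)$ has a gap on $(\xi_1,\xi_2)$. It decays exponentially by Lemma \ref{lem:weyl}(ii), so its Fourier transform is real analytic and vanishes identically. By Lemma \ref{lem:weyl}(iii), $L_2=0$. Now \eqref{twogaps} says that $L_1$ has gaps on two open intervals that cover $\R$, whence $L_1=0$. This contradicts the invertibility of $M(0)$.

\emph{Step 2. There is a state $(\bar u,\bar v)$ such that $\av\eta=\eta(\bar u,\bar v)$ for every plane wave of real frequency.}

The reflection \eqref{refl} takes $\psi^\pm_{-k}$ to the plane wave
\[
\chi_k^\pm=e^{ikz}\,\gamma^\pm(r,-k)\,\big(\theta^\pm(r,-k),1\big)\, .
\]
Step 1, applied to the reflected measure, gives $\bar z\in\R$ such that $\cM\chi_k^+$ has a gap on $(\bar z,\infty)$ and $\cM\chi_k^-$ has a gap on $(-\infty,\bar z)$. Let $(\bar u,\bar v)$ be the state with Riemann invariants $(\bar w,\bar z)$, and let $\bar r=\bar w-\bar z$.

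Define $\bar M(k)$ by $\bar M(k)\mathbf e=\cM\psi$, where $\psi=e^{ik(w-\bar w)}(a,b)$ and $(a,b)(\bar r)=\mathbf e$. Thus $\mathbf e$ is the value of $\psi$ at $(\bar u,\bar v)$. Put
\[
\Theta(k)=\begin{pmatrix}1&\theta^+(\bar r,-k)\\ \theta^-(\bar r,k)&1\end{pmatrix}.
\]
The two columns of $\bar M\Theta$ are
\[
\frac{e^{-ik\bar w}}{\gamma^-(\bar r,k)}\,\cM\psi_k^-\qquad\mbox{and}\qquad\frac{e^{-ik\bar z}}{\gamma^+(\bar r,-k)}\,\cM\chi_k^+\, .
\]
By \eqref{mult}, both have a gap on $(0,\infty)$. The entries of $\Theta$ belong to $\cH^-$, and $\re\det\Theta>0$ for $\im k\le0$, $k\ne0$, by Lemma \ref{lem:weyl}(i). For $s>0$ we multiply on the right by $(s+\det\Theta)^{-1}\operatorname{adj}\Theta$, whose entries are in $\cH^-$. This shows that
\[
\frac{\det\Theta}{s+\det\Theta}\,\bar M\quad\mbox{has a gap on }(0,\infty)\, .
\]
The scalar factor is bounded by one and tends to one as $s\to0$. Hence $\bar M$ has a gap on $(0,\infty)$.

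The same argument with $\psi_k^+$, $\chi_k^-$ and $\cH^+$ gives a gap on $(-\infty,0)$. The Fourier transform of $\bar M$ is therefore supported at the origin. Being bounded and continuous, $\bar M$ is constant. Since $\bar M(0)\mathbf e$ is the pair $(\eta,q)$ that corresponds to $\mathbf e$ at $(\bar u,\bar v)$, the claim follows.

\emph{Step 3. Conclusion.} Take the plane wave with $(\eta,q)=(1,0)$ at $(\bar u,\bar v)$. It has the form $\eta_k=e^{ik(v-\bar v)/2}f_k(u)$, where $f_k$ is the real function that solves
\[
f_k(u)=1-\frac{k^2}{4}\int_{\bar u}^u(u-s)\,\sigma'(s)\,f_k(s)\,ds\, .
\]
By \eqref{bound}, $|f_k|\le C$ uniformly in $k$. Consequently $4k^{-2}(1-\re\eta_k)$ converges pointwise as $k\to0$ to
\[
E=\tfrac12(v-\bar v)^2+\int_{\bar u}^u(u-s)\,\sigma'(s)\,ds\, ,
\]
and is bounded in modulus by $CE$, which is $\nu$-integrable. Step 2 gives $\av{1-\re\eta_k}=0$, and so $\av E=0$. Since $E>0$ away from $(\bar u,\bar v)$, the measure $\nu$ is the Dirac mass at that state.
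\end{proof}

\subsection{Generic stresses}
Fix $m\ge0$. The functions $g$ allowed in \eqref{H1} form a Fr\'echet space $\mathcal X$, with the seminorms $\|g'\|_{L^1}$ and $\|g\|_{C^j[-j,j]}$, $j\ge1$.

\begin{theorem}\label{thm:gen}
The set $\mathcal G_m$ of those $g\in\mathcal X$ for which every Tartar measure is a Dirac mass is a dense $G_\delta$ subset of $\mathcal X$.
\end{theorem}

\begin{proof}
The complement of $\mathcal G_m$ is the union of the sets $\mathcal F_N$, $N\ge1$, of those $g$ that admit a Tartar measure with
\[
\av{v^2+|u|^{m+2}}\le N\, , \qquad \iint\min\{1,|U-U'|\}\,d\nu(U)\,d\nu(U')\ge\frac1N\, .
\]
Let $g_j\in\mathcal F_N$ converge to $g$. A subsequence of the corresponding measures converges weakly to a probability measure obeying the same two bounds. In the original variables the plane waves are $(\eta,q)=e^{ikv/2}(f_1,f_2)(u)$, with $f_1'=\frac{ik}2f_2$ and $f_2'=\frac{ik}2\sigma'f_1$. For fixed data at $u=0$ they converge locally uniformly as $j\to\infty$, and \eqref{bound} holds uniformly in $j$. All integrands in \eqref{tartar} are thus bounded by $C(1+|u|)^{m/2}$, and \eqref{tartar} passes to the limit. Hence $\mathcal F_N$ is closed.

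Functions with compactly supported derivative are dense in $\mathcal X$. For such a function, $g\circ\tan$ is smooth on $[-\frac\pi2,\frac\pi2]$ and can be approximated there by polynomials in every $C^j$ norm. So polynomials in $\arctan u$ are dense in $\mathcal X$, and the nonconstant ones satisfy \eqref{H2}. By Theorem \ref{thm:red}, $\mathcal G_m$ is dense.
\end{proof}

\subsection{The vanishing viscosity limit}
Consider \eqref{visc} on the circle $\T=\R/\mathbb Z$. Smooth solutions satisfy
\begin{equation}\label{energy}
\begin{aligned}
\frac{d}{dt}\int\Big(\tfrac12v^2+W(u)\Big)dx+\eps\int v_x^2\,dx&=0\, ,\\
\frac{d}{dt}\int\Big(\tfrac12(v-\eps u_x)^2+W(u)\Big)dx+\eps\int\sigma'(u)\,u_x^2\,dx&=0\, .
\end{aligned}
\end{equation}
The second identity follows from $(v-\eps u_x)_t=\sigma(u)_x$. For fixed $\eps$ these identities bound $u$ in $H^1(\T)$, hence in $L^\infty$, and smooth data give rise to global smooth solutions; see \cite{GMM,Da69}. We consider solutions $(u_n,v_n)$ with viscosities $\eps_n\to0$ whose data may oscillate, subject only to
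\begin{equation}\label{data}
\sup_n\int_\T\Big(v_n^2+W(u_n)+\eps_n^2(\del_xu_n)^2\Big)(0,x)\,dx<\infty\, .
\end{equation}

\begin{theorem}\label{thm:visc}
Let $\sigma$ satisfy \eqref{H1}. Assume that \eqref{H2} holds or, more generally, that $g\in\mathcal G_m$.
\begin{itemize}
\item[(i)] Under \eqref{data}, a subsequence of $(u_n,v_n)$ converges almost everywhere and in $L^1_{\rm loc}([0,\infty)\times\T)$ to a weak solution of \eqref{elast}. Its initial value is the weak limit of the data.
\item[(ii)] For all $u_0\in L^{m+2}(\T)$ and $v_0\in L^2(\T)$, the system \eqref{elast} has a global weak solution with data $(u_0,v_0)$. It is a strong limit of solutions of \eqref{visc} and satisfies
\[
\int_\T\Big(\tfrac12v^2+W(u)\Big)(t,x)\,dx\le\int_\T\Big(\tfrac12v_0^2+W(u_0)\Big)dx\qquad\mbox{for a.e. }t>0\, .
\]
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{energy} and \eqref{data}, $u_n$ is bounded in $L^\infty_tL^{m+2}_x$, $v_n$ is bounded in $L^\infty_tL^2_x$, and
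\begin{equation}\label{diss}
\eps_n\iint\Big((\del_xv_n)^2+c(u_n)^2(\del_xu_n)^2\Big)dx\,dt\le C\, .
\end{equation}
A subsequence generates a Young measure $\nu_{t,x}$, which has finite energy for a.e. $(t,x)$ and represents the weak limits of all equi-integrable composite functions \cite{Ba}.

Let $(\eta,q)$ be a plane wave of real frequency $k$. Then $\eta_v=\frac{ik}2\eta$ and $\eta_u=\frac{ik}2q$, and along solutions of \eqref{visc}
\[
\eta_t-q_x=\frac{ik}{2}\,(\eps\,\eta\,v_x)_x+\frac{k^2}{4}\,\eps\,\big(\eta\,v_x^2+q\,u_xv_x\big)\, .
\]
By \eqref{bound} and \eqref{diss}, the first term on the right tends to zero in $H^{-1}_{\rm loc}$ and the second is bounded in $L^1$. Moreover, $\eta$ and $q$ are bounded in $L^s_{\rm loc}$ for some $s>2$, so the left side is bounded in $W^{-1,s}_{\rm loc}$. According to Murat's lemma \cite{Mu81}, these three properties make the left side precompact in $H^{-1}_{\rm loc}$.

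The div-curl lemma \cite{Mu78,Ta} then shows that $\eta_1q_2-\eta_2q_1$ passes to the weak limit for any two such pairs. This is \eqref{tartar} for $\nu_{t,x}$. Outside one null set it holds for all rational frequencies, and by continuity for all real ones.

So $\nu_{t,x}$ is a Tartar measure, hence a Dirac mass, and a further subsequence converges almost everywhere. The functions $u_n$, $v_n$ and $\sigma(u_n)$ are equi-integrable on bounded time intervals, because $|\sigma(u)|\le C(1+|u|)^{m+1}$. We may therefore pass to the limit in the weak form of \eqref{visc}, which proves (i). For (ii), mollify the data at the scale $\sqrt{\eps_n}$. Then \eqref{data} holds and the initial energies converge. The inequality follows from \eqref{energy} and Fatou's lemma.
\end{proof}

\begin{remark}
The local inequality $(\frac12v^2+W)_t\le(\sigma v)_x$ holds on any open set where the approximations stay bounded. We do not claim it in general, since the energy estimate does not control the flux $\sigma(u)v$.
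\end{remark}

\section{Bounded oscillations for an analytic stress}\label{sec:bdd}

For measures of compact support, which are the setting of \cite{Ta,Di}, no information about $\beta$ at infinity is needed. The reason is the following fact.

\begin{lemma}\label{lem:strip}
Assume \eqref{H0}. If \eqref{dirac} has a nonzero real smooth solution on $\R^2$ supported in a strip $\{|w|\le C\}$, then $\beta\equiv0$.
\end{lemma}

\begin{proof}
From \eqref{dirac} we get $(A^2)_z+(B^2)_w=0$, that is, $\del_v(A^2+B^2)=\del_r(A^2-B^2)$. The support meets each line $v=\mbox{const}$ in a bounded set, so $\int(A^2+B^2)\,dr$ is independent of $v$. The integral of $A^2+B^2$ over $\{|r|<S\}$ is therefore $O(1+S)$. The functions
\[
(a,b)(r,k)=\int(A,B)(w,w-r)\,e^{-ikw}\,dw
\]
are entire in $k$ and solve \eqref{ode}. For each $k\in\C$ they satisfy
\[
\int_{-S}^S\big(|a|^2+|b|^2\big)\,dr\le C_k(1+S)\, .
\]
Suppose that $\im k\ne0$ and that $|b|^2-|a|^2$ is positive at some point. By \eqref{flux} it then grows exponentially, either as $r\to\infty$ or as $r\to-\infty$, which is impossible. Hence $|b|\le|a|$ for all $r$ and $k$.

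For no $r$ does $a(r,\cdot)$ vanish identically, since otherwise the solution would be zero by uniqueness for \eqref{ode}. Thus $\theta=b/a$ extends to a bounded entire function of $k$, and it depends on $r$ only. As in Lemma \ref{lem:weyl}, the equation \eqref{ricc} gives $\theta\equiv0$ and $\beta\equiv0$.
\end{proof}

\begin{theorem}\label{thm:bdd}
Let $\sigma$ be real analytic and not affine, and assume \eqref{H0}. Then every Tartar measure with compact support is a Dirac mass.
\end{theorem}

\begin{proof}
Let $[w_-,w_+]\times[z_-,z_+]$ be the smallest rectangle containing $\supp\nu$, and suppose it is not a point. After a reflection we may assume that $z_-<z_+$.

\emph{Step 1. Traces on the edges.} This step follows \cite{Di}. For real $\lambda$, the function $\psi_\lambda=e^{\lambda z}(a,b)(r)$ is an entropy if $a'=\lambda a+\beta b$ and $b'=\beta a$. Fix a compact interval containing the values of $r$ on $\supp\nu$. Prescribe $(a,b)=(0,1)$ at its right endpoint if $\lambda>0$, and at its left endpoint if $\lambda<0$. Then $a=O(1/|\lambda|)$ and $b=1+O(1/|\lambda|)$ on this interval.

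Let $N(\lambda)=\av{e^{\lambda z}/h}$. Along a sequence $\lambda\to\infty$, the measures $e^{\pm\lambda z}\nu/N(\pm\lambda)$ converge weakly to nonzero measures $\mu^\pm$ supported on the edges $z=z_\pm$. Moreover,
\[
\frac{\cM\psi_{\pm\lambda}}{N(\pm\lambda)}\to(1,-\kappa_\pm)^T\, , \qquad \kappa_\pm=\int h\,d\mu^\pm\, .
\]
For the pair $\psi_\lambda$, $\psi_{-\lambda}$ the left side of \eqref{tartar} is $O(1/\lambda)$ by \eqref{cross}, while $N(\lambda)N(-\lambda)\ge\av{1/h}^2$. Hence $\kappa_+=\kappa_-$. Pairing $\psi_{\pm\lambda}$ with a fixed entropy gives $2\int A\,d\mu^\pm=\av q+\kappa_\pm\av\eta$. We conclude that
\begin{equation}\label{trace}
\int A(w,z_+)\,d\mu^+(w)=\int A(w,z_-)\,d\mu^-(w)\qquad\mbox{for every smooth entropy}.
\end{equation}

\emph{Step 2. A wave that is not reflected.} In the Banach space of finite measures on $[w_-,w_+]$, consider the linear differential equation
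\[
\frac{d\cA}{dz}=-\beta(w-z)\,\cB(w,z)\,dw\, , \qquad \cB(w,z)=\int_{[w_-,w]}\beta(y-z)\,\cA(z)(dy)\, , \qquad \cA(z_-)=\mu^-\, .
\]
Its coefficient is a bounded operator that depends analytically on $z\in\R$. The solution therefore exists on $\R$, and $z\mapsto\cB(w_+,z)$ is real analytic.

For any smooth entropy $(A,B)$, the system \eqref{dirac} and an integration by parts in $w$ give
\[
\frac{d}{dz}\int A\,d\cA=-\int B\,d_w\cB-\int_{w_-}^{w_+}B_w\,\cB\,dw=-B(w_+,z)\,\cB(w_+,z)\, .
\]
Take the solution of the Goursat problem with data $A(w,z_+)=0$ and $B(w_+,z)=f(z)$, where $f$ is an arbitrary smooth function. Integrating over $[z_-,z_+]$ and using \eqref{trace}, we find
\[
\int_{z_-}^{z_+}f(z)\,\cB(w_+,z)\,dz=0\, .
\]
Hence $\cB(w_+,\cdot)$ vanishes on $[z_-,z_+]$, and by analyticity on all of $\R$.

It follows that $(\cA,\cB)$, extended by zero for $w\notin[w_-,w_+]$, is a nonzero distributional solution of \eqref{dirac} on $\R^2$. Mollifying it in the variable $v$ with a narrow kernel gives another nonzero solution supported in a strip. The new solution is smooth. Indeed, $\cB$ and $\cA-\mu^-$ are locally bounded functions, so all $v$-derivatives of the mollified pair are locally bounded, and \eqref{dirac} expresses $r$-derivatives through $v$-derivatives. By Lemma \ref{lem:strip}, $\sigma$ is affine, a contradiction.
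\end{proof}

\section{Sustained oscillations for a stress with two inflection points}\label{sec:sust}

The preceding proofs indicate where to look for a counterexample. The potential should be free of reflections, and so it must have a singularity somewhere. The singularity need not lie in the range of the solution.

\subsection{A stress without reflections}
Let $K=1+\frac{3\pi}2+2\pi j$, where $j$ is a large integer, and let $r_*=1-K$, so that $\sin r_*=1$. The function
\[
h(r)=\frac{K+r-\sin r}{K+r+\sin r}
\]
is analytic on $[r_*,\infty)$, vanishes at $r_*$, is positive for $r>r_*$, and tends to one at infinity. Thus $u=\int_0^rh^{-2}$ maps $(r_*,\infty)$ onto $\R$, and the formula $\sigma_*(u)=\int_0^rh^2$ defines a real analytic stress on $\R$ with $\sigma_*'=h^4>0$. The notation agrees with that of section \ref{sec:ent}, and
\begin{equation}\label{betaex}
\beta(r)=\frac{1-\cos r}{K+r-\sin r}-\frac{1+\cos r}{K+r+\sin r}\, .
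\end{equation}
Hypothesis \eqref{H0} fails, because $r\to r_*$ as $u\to-\infty$.

Only the range $|r|\le4$ will be used. There $K\beta\to-2\cos r$ in $C^1$ as $K\to\infty$. For large $K$, the function $\sigma_*''$ therefore has exactly two zeros in this range, both simple, and it is positive at both endpoints. Let $\sigma$ be a smooth stress that agrees with $\sigma_*$ for $|r|\le4$, such that $\sigma''$ is positive and bounded outside this range and $\sigma'$ has finite positive limits at $\pm\infty$. It satisfies \eqref{H1} with $m=0$ and has exactly two inflection points.

Introduce the vector and the symmetric matrix
\[
\Phi(w)=\begin{pmatrix}\cos w\\ \sin w\end{pmatrix}, \qquad \Omega(w,z)=\frac K2\,I+\int_z^w\Phi(s)\Phi(s)^T\,ds\, .
\]
In the basis rotated by the angle $\frac12(w+z)$, the matrix $\Omega$ is diagonal with entries $\frac12(K+r\pm\sin r)$. In the same basis $\Phi(w)$ and $\Phi(z)$ have components $(\cos\frac r2,\pm\sin\frac r2)$. Comparing with \eqref{betaex}, we obtain
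\begin{equation}\label{key}
\Phi(w)^T\,\Omega^{-1}\,\Phi(z)=-\beta(w-z)\, .
\end{equation}

\subsection{Periodic solutions}
We need a real analytic, $2\pi$-periodic profile $p$ with
\begin{equation}\label{prof}
|p|<2\, , \qquad \int_0^{2\pi}p\,d\alpha=0\, , \qquad \int_0^{2\pi}e^{ip}\,d\alpha=0\, .
\end{equation}
Take $p(\alpha)=R\tanh(\Lambda\cos\alpha)$. Since $p(\alpha+\pi)=-p(\alpha)$, the integrals of $p$ and $\sin p$ vanish. The integral of $\cos p$ is positive for $R=0$, and it is negative for $R=2$ when $\Lambda$ is large. Hence \eqref{prof} holds for some $R\in(0,2)$. The profile does not depend on $K$.

We use characteristic coordinates $(\alpha,y)\in\R^2$ and set
\[
w=p(\alpha)\, , \qquad z=-p(y)\, , \qquad \omega(\alpha,y)=\int_0^\alpha\Phi\big(p(s)\big)\,ds-\int_0^y\Phi\big(-p(s)\big)\,ds\, .
\]
Then $|r|<4$ and, by \eqref{prof}, $\omega$ is $2\pi$-periodic in each variable. With $w'=dw/d\alpha$ and $z'=dz/dy$, define
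\[
a=1-w'\,\Phi(w)^T\Omega^{-1}\omega\, , \qquad b=1-z'\,\Phi(z)^T\Omega^{-1}\omega\, .
\]
These functions are analytic and periodic, and $a$, $b$, $h$ are all equal to $1+O(1/K)$.

Since $\Omega_\alpha=w'\,\Phi(w)\Phi(w)^T$ and $\Omega_y=-z'\,\Phi(z)\Phi(z)^T$, we have
\[
(\Omega^{-1}\omega)_\alpha=a\,\Omega^{-1}\Phi(w)\, , \qquad (\Omega^{-1}\omega)_y=-b\,\Omega^{-1}\Phi(z)\, .
\]
Together with \eqref{key} this yields $a_y=-\beta w'b$ and $b_\alpha=\beta z'a$. We also have $h_\alpha=\beta hw'$ and $h_y=-\beta hz'$. Therefore
\[
\Big(\frac ah\Big)_y=\frac\beta h\,(z'a-w'b)=\Big(\frac bh\Big)_\alpha\, , \qquad (ha)_y=-\beta h\,(z'a+w'b)=-(hb)_\alpha\, .
\]
So there are analytic functions $t(\alpha,y)$ and $x(\alpha,y)$ with
\begin{equation}\label{hodo}
dt=\frac1h\,(a\,d\alpha+b\,dy)\, , \qquad dx=h\,(a\,d\alpha-b\,dy)\, .
\end{equation}

The derivative of the map $(\alpha,y)\mapsto\frac12(t+x,t-x)$ is $I+O(1/K)$, uniformly on $\R^2$. For large $K$ this map is an analytic diffeomorphism of $\R^2$, and $w$, $z$ become analytic functions of $(t,x)$. By \eqref{hodo}, $dx=-c\,dt$ along the curves $\alpha=\mbox{const}$, on which $w$ is constant. Likewise $dx=c\,dt$ along the curves $y=\mbox{const}$, on which $z$ is constant. These are the equations \eqref{diag}.

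It remains to identify the periods. Let $Q=\operatorname{diag}(1,-1)$. Interchanging $\alpha$ and $y$ takes $(w,z)$ to $(-z,-w)$ and leaves $h$ unchanged. It takes $\Omega$ to $Q\Omega Q$ and $\omega$ to $-Q\omega$. As $\Phi(-s)=Q\Phi(s)$, it follows that $a(y,\alpha)=b(\alpha,y)$. Consequently, if a shift of $\alpha$ by $2\pi$ moves $(t,x)$ by $(T,X)$, then a shift of $y$ by $2\pi$ moves it by $(T,-X)$. Here $T,X>0$. We have proved

\begin{proposition}\label{prop:per}
For $K$ large, the system \eqref{elast} with the stress $\sigma$, or with $\sigma_*$, has a nonconstant real analytic solution $(U,V)$ on $\R^2$ with period $2T$ in $t$ and period $2X$ in $x$.
\end{proposition}

\subsection{Sustained oscillations}
The rescaled functions
\[
(U_n,V_n)(t,x)=(U,V)(2Xnt,2Xnx)
\]
are smooth solutions of \eqref{elast} on $\R\times\T$, and they conserve every entropy. They generate a Young measure $\nu$ that does not depend on $(t,x)$. By the div-curl lemma, $\nu$ is a Tartar measure. The Jacobian of \eqref{hodo} has modulus $2ab$, so $\nu$ is the image of the normalized measure $ab\,d\alpha\,dy$ on $[0,2\pi]^2$.

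On $|r|\le4$ we have $h=1-\frac2K\sin r+O(K^{-2})$, and hence
\[
u=r+O(K^{-1})\, , \qquad \sigma(u)-u=\int_0^r\big(h^2-h^{-2}\big)=\frac8K\,(\cos r-1)+O(K^{-2})\, .
\]
Since $r=p(\alpha)+p(y)$, the conditions \eqref{prof} give $\av u=O(K^{-1})$ and $\av{\cos r}=O(K^{-1})$. Therefore
\begin{equation}\label{defect}
\av{\sigma(u)}-\sigma(\av u)=-\frac8K+O(K^{-2})\, ,
\end{equation}
which is nonzero for large $K$. We now fix such a $K$.

Finally, let $(u_n,v_n)$ solve \eqref{visc} with the stress $\sigma$, with $\eps_n=e^{-n^2}$, and with the same data as $(U_n,V_n)$. These data satisfy \eqref{data}. The relative energy
\[
H_n(t)=\int_\T\Big(\tfrac12(v_n-V_n)^2+W(u_n)-W(U_n)-\sigma(U_n)(u_n-U_n)\Big)dx
\]
controls the squared $L^2$ distance between the two solutions, because $\sigma'$ is bounded away from zero. Since $\sigma''$ is bounded and $|\del_xV_n|\le Cn$, we have
\[
\begin{aligned}
H_n'&=\int\del_xV_n\,\big(\sigma(u_n)-\sigma(U_n)-\sigma'(U_n)(u_n-U_n)\big)\,dx-\eps_n\int\del_xv_n\,\del_x(v_n-V_n)\,dx\\
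&\le Cn\,H_n+C\eps_nn^2\, .
\end{aligned}
\]
As $H_n(0)=0$, we get $H_n(t)\le C\eps_nn\,e^{Cnt}$, which tends to zero uniformly on bounded time intervals. So $(u_n,v_n)$ generates the same Young measure $\nu$. In summary:

\begin{theorem}\label{thm:ex}
There is a smooth stress $\sigma$ that satisfies \eqref{H1} with $m=0$, whose second derivative has exactly two zeros, both simple, and which has the following properties.
\begin{itemize}
\item[(i)] The system \eqref{elast} has a nonconstant real analytic solution that is periodic in $x$ and $t$.
\item[(ii)] There is a compactly supported Tartar measure $\nu$ with $\av{\sigma(u)}\ne\sigma(\av u)$.
\item[(iii)] There are solutions of \eqref{visc}, with $\eps_n\to0$ and data satisfying \eqref{data}, that generate the Young measure $\nu$ on all of $(0,\infty)\times\T$. In particular, no subsequence converges strongly.
\end{itemize}
Properties (i) and (ii) also hold for the stress $\sigma_*$, which is real analytic on $\R$.
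\end{theorem}

\begin{remark}
The stress $\sigma$ shows that analyticity cannot be replaced by smoothness in Theorems \ref{thm:red}, \ref{thm:visc}(i) and \ref{thm:bdd}. The stress $\sigma_*$ shows that \eqref{H0} cannot be dropped from Theorem \ref{thm:bdd}. In these examples the oscillations are induced by the data. We do not know whether, for a stress outside $\mathcal G_m$, oscillations can develop from strongly convergent data.
\end{remark}

\end{document}
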